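\documentclass[onefignum,onetabnum]{siamart190516}
\usepackage{amsfonts,amssymb}
\newsiamremark{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}

\title{The sharp threshold for reconstructing almost every word from its subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-deck of a word is the multiset of its subsequences of length $k$. In this paper, we find how large $k$ must be for almost every binary word of length $n$ to be determined by its $k$-deck. The threshold is $(1+o(1))\log_2 n$, whereas the best published upper bound known to us has order $\sqrt n$. We regard a word as a piecewise linear path, so that two words share a deck exactly when their paths have matching iterated integrals. Integration by parts turns this into an equality of moments for two point sets over a finite field. We then prove a rigidity theorem showing that, for typical paths, these moments can match only if the paths coincide. The same theorem shows that, for fixed $\kappa\geq3$, the Reed--Muller code of length $2^m$ with parity checks of degree $\kappa$ corrects $\Omega(m^{\kappa-2})$ random errors.
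\end{abstract}

\section{Introduction}

Recovering a word from its subsequences is a basic problem in combinatorics and in the study of deletion channels. For words $u,w$ over the alphabet $\{a,b\}$, let $\binom{u}{w}$ be the number of occurrences of $w$ as a (not necessarily contiguous) subsequence of $u$.

\begin{definition}
The \textbf{$k$-deck} of $u\in\{a,b\}^n$ is the list of counts $\binom uw$ with $|w|=k$. It \textbf{determines} $u$ if no other word of length $n$ has the same list. We write $D_k(n)$ for the number of distinct $k$-decks.
\end{definition}

The question of how large $k$ has to be goes back to Kalashnik \cite{Kal} and Manvel et al.\ \cite{MMSSS}. Scott \cite{Sco} showed that $k=O(\sqrt{n\log n})$ determines every word. Krasikov and Roditty \cite{KR} reduced this to $O(\sqrt n)$ using \cite{BEK}, and the constant was improved in \cite{FK}. Conversely, Dud\'{\i}k and Schulman \cite{DS} constructed words which require $k\geq\exp(c\sqrt{\log n})$. Special classes of words are treated in \cite{AAH}, and the growth of $D_k(n)$ for fixed $k$ is studied in \cite{CKK,NP}. Richomme and Rosenfeld \cite{RR} recover a random word from few adaptively chosen counts, but they count very long subsequences. For the deck of a typical word, we know of no published bound below the worst-case one.

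In this paper, we settle the typical case, including the leading constant. The worst-case problem is not addressed.

The problem has a parallel in the view of splitting methods taken by Foster, dos Reis and Strange \cite{FRS}. They describe a splitting method by a piecewise linear driving path, and read off its accuracy from the iterated integrals that the path matches. A word $u$ gives such a path $\gamma^u$ in the plane, with a horizontal unit piece for each $a$ and a vertical one for each $b$. Two words have the same $k$-deck precisely when the iterated integrals of their paths match up to level $k$.

\begin{example}
The words $abba$ and $baab$ give the two Strang splittings. Both have the $2$-deck $\{aa,ab,ab,ba,ba,bb\}$, which reflects the fact that both methods have order two. Their $3$-decks differ, since only the first word contains $aba$.
\end{example}

In \cite{FRS}, integration by parts identifies certain iterated integrals with moments of the path, such as $\int(\gamma^\omega)^2\,d\gamma^\tau$, and paths are designed to match them. A similar, classical conversion is one step in showing that a random path cannot be matched by any other word.

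\begin{theorem}[Reconstruction threshold (informal version)]
Fix $\varepsilon>0$ and let $u\in\{a,b\}^n$ be uniformly random. As $n\to\infty$, the probability that the $k$-deck determines $u$ tends to
\[
0\quad\text{if }k\leq(1-\varepsilon)\log_2n,\qquad\qquad 1\quad\text{if }(1+\varepsilon)\log_2n\leq k\leq n.
\]
Moreover, $D_k(n)=2^{o(n)}$ in the first case and $D_k(n)=(1-o(1))2^n$ in the second.
\end{theorem}

The main difficulty is the constant. The usual way to recover $n$ points from their moments is to form a moment matrix of rank $n$, as in Prony's method or the decoding of Reed--Muller codes in \cite{ASW,SSV}. A moment matrix built from a $k$-deck has rank $O(2^{k/2})$, so that approach cannot work much below $k=2\log_2n$.

To go further, we divide the coordinates of each point into a short label and a long string of bits. Moments of high degree in the labels produce a linear map between the two point sets, and few such maps are possible. Moments of degree two in the bits force this map to be nearly multiplicative. A linearity test then shows that it pairs up nearby points.

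The paper is organised as follows. Section \ref{sec:prelim} relates decks to iterated integrals. Section \ref{sec:rigid} proves the rigidity theorem, and Section \ref{sec:paths} applies it to random paths to obtain our main result, Theorem \ref{thm:main}. Section \ref{sec:apps} gives three applications. The probabilistic estimates are proved in Appendix \ref{app:est}.

\subsection{Notation}
Logarithms are to base two, and $\lambda:=\log n$. The prefix of $u$ of length $t$ is $u_{\leq t}$. For Boolean vectors, $|x-y|$ is the Hamming distance, $x\wedge y$ is the coordinatewise product, $x\oplus y$ is the sum modulo two, and $\Delta_x$ is the diagonal matrix with diagonal $x$. We regard $\{0,1\}$ as a subset of whichever field is in use. A subspace of dimension $e$ contains at most $2^e$ Boolean vectors, because it projects injectively onto some $e$ coordinates. All implied constants are absolute.

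\section{Iterated integrals and preliminary results}\label{sec:prelim}

Treat $a$ and $b$ as noncommuting variables. The iterated integrals of $\gamma^u$ are the coefficients of $e^{u_1}\cdots e^{u_n}$, while the subsequence counts are the coefficients of
\[
S(u):=(1+u_1)\cdots(1+u_n)=\sum_w\binom uw\,w .
\]
The substitution $a\mapsto e^a-1$, $b\mapsto e^b-1$ takes the second series to the first, and it is invertible modulo words of length greater than $k$. Furthermore, for $|w'|\leq k\leq n$,
\[
\sum_{|w|=k}\binom uw\binom w{w'}=\binom{n-|w'|}{k-|w'|}\binom u{w'} .
\]
Hence, given $n$, the following carry the same information: the $k$-deck, the counts of length at most $k$, and the iterated integrals up to level $k$. We work with $S(u)$ because its coefficients are integers.

Let $V_q$ be the set of integer linear combinations of the functions $u\mapsto\binom uw$ with $|w|\leq q$. For a letter $c$, define the integral of a function $F$ along the path by
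\[
I_cF(u):=\sum_{0\leq t<|u|,\ u_{t+1}=c}F(u_{\leq t}).
\]
The next lemma is the discrete form of the shuffle identity used in \cite[Appendix A]{FRS}. It is classical \cite{CFL}.

\begin{lemma}[Integration by parts]\label{lem:ibp}
We have $I_cV_q\subset V_{q+1}$ and $V_q\cdot V_{q'}\subset V_{q+q'}$. The function $u\mapsto\binom{|u|}{e}$ belongs to $V_e$.
\end{lemma}
\begin{proof}
The first inclusion holds because $I_c\binom{\cdot}{w}=\binom{\cdot}{wc}$. The second follows by induction on $q+q'$ from
\[
I_cF\cdot I_{c'}F'=I_c(F\cdot I_{c'}F')+I_{c'}(F'\cdot I_cF)+\mathbf 1_{c=c'}\,I_c(FF').
\]
Finally, $\binom{|u|}{e}=\sum_{|w|=e}\binom uw$.
\end{proof}

Given a field, let $A_q$ be the algebra of polynomials in $a,b$ modulo words of length greater than $q$. We write $S_q(u)$ for the image of $S(u)$ in $A_q$. It is invertible, and $S_q(uv)=S_q(u)S_q(v)$.

\begin{lemma}\label{lem:fresh}
Let $U\subset A_q$ be a subspace, let $g\in A_q$ be invertible and let $x\in\{a,b\}^q$ be uniformly random. Then the probability that
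\[
gS_q(x)\in U+\spn\{gS_q(x'):|x'|<q\}
\]
is at most $2^{-q}\dim U$.
\end{lemma}
\begin{proof}
If $|x'|\leq q$, then $S_q(x')$ equals $x'$ plus shorter words. These elements therefore form a basis of $A_q$. So the $2^q$ possible values of $gS_q(x)$ are linearly independent modulo the displayed span, and at most $\dim U$ of them lie in the image of $U$.
\end{proof}

We shall quote three results.
\begin{enumerate}
\item[(R1)] \emph{Linearity test} \cite{BLR,BCHKS}. Let $f:\F_2^s\to\F_2$ satisfy $f(x\oplus z)\neq f(x)\oplus f(z)$ for a fraction $\epsilon$ of pairs $(x,z)$. Then $f$ differs from some linear function on at most a fraction $\epsilon$ of inputs.
\item[(R2)] \emph{Bounded differences} \cite{McD}. If $f:\{0,1\}^s\to\mathbb R$ is $1$-Lipschitz for the Hamming distance and $\tau\geq0$, then $f\leq\bE f-\tau$ on at most a fraction $e^{-2\tau^2/s}$ of the cube.
\item[(R3)] \emph{Zeros at one} \cite{BEK}. There is a constant $c_0$ such that a nonzero real polynomial of degree at most $D$, with coefficients in $\{0,\pm1\}$, vanishes at $1$ to order at most $c_0\sqrt D$.
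\end{enumerate}

\section{Rigidity of moment matching}\label{sec:rigid}

This section does not involve words. We show that very few point sets can have their moments matched by a distant point set of comparable size.

\subsection{Approximately multiplicative matrices}

Let $J$ be an $s\times s'$ matrix over any field, with $s\geq1$. For $x\in\{0,1\}^s$ and $y\in\{0,1\}^{s'}$, put
\[
\rho(x,y):=\rk(\Delta_xJ-J\Delta_y).
\]
Given $\delta>0$, we call $(x,y)$ \emph{compatible} if $x=Jy$ and $\rho(x,y)\leq\delta s$. Let $\mathcal X$ be the set of $x$ which occur in a compatible pair.

\begin{lemma}\label{lem:stab}
There is an absolute constant $\delta\in(0,\frac12)$ with the following property. If $s'\leq(1+\delta)s$ and $|\mathcal X|\geq2^{(1-\delta)s}$, then $s'\geq1$ and there is a map $\pi:\{1,\dots,s'\}\to\{1,\dots,s\}$ such that every compatible pair satisfies
\[
\#\{i:y_i\neq x_{\pi(i)}\}<s'/10 .
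\]
\end{lemma}
\begin{proof}
The image of $J$ contains $\mathcal X$, so $\rk J\geq(1-\delta)s$. Thus $s'\geq(1-\delta)s$ and $\dim\ker J\leq2\delta s$. For all Boolean vectors, we have
\begin{align}
\rho(\tilde x,y)&\leq\rho(x,y)+|x-\tilde x|,\label{eq:r1}\\
\rho(x\wedge\tilde x,y\wedge\tilde y)&\leq\rho(x,y)+\rho(\tilde x,\tilde y),\label{eq:r2}\\
\rho(x\oplus\tilde x,y\oplus\tilde y)&\leq2\rho(x,y)+2\rho(\tilde x,\tilde y),\label{eq:r3}\\
|y-\tilde y|&\leq\rho(x,y)+\rho(x,\tilde y)+2\delta s.\label{eq:r4}
\end{align}
The first inequality is clear. The second follows from
\[
\Delta_x\Delta_{\tilde x}J-J\Delta_y\Delta_{\tilde y}=\Delta_x(\Delta_{\tilde x}J-J\Delta_{\tilde y})+(\Delta_xJ-J\Delta_y)\Delta_{\tilde y},
\]
and the third then follows from $x\oplus\tilde x=x+\tilde x-2(x\wedge\tilde x)$. For the last, note that $|y-\tilde y|=\rk(\Delta_y-\Delta_{\tilde y})\leq\rk\big(J(\Delta_y-\Delta_{\tilde y})\big)+\dim\ker J$.

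We first extend compatibility to the whole cube. Let $\tau$ be the mean distance of a point of $\{0,1\}^s$ from $\mathcal X$. By (R2), $2^{-\delta s}\leq e^{-2\tau^2/s}$, so $\tau\leq\sqrt\delta s$. Given any $x$, averaging gives a point $z$ for which the distances of $z$ and $x\oplus z$ from $\mathcal X$ sum to at most $2\sqrt\delta s$. So there are compatible pairs $(x_1,y_1)$ and $(x_2,y_2)$ with $|x-(x_1\oplus x_2)|\leq2\sqrt\delta s$. Setting $f(x):=y_1\oplus y_2$, we obtain from (\ref{eq:r1}) and (\ref{eq:r3}) that
\[
\rho(x,f(x))\leq6\sqrt\delta s\qquad\text{for all }x\in\{0,1\}^s .
\]
Write $y\approx\tilde y$ when $|y-\tilde y|=O(\sqrt\delta s)$. Since $\rho(\mathbf 1,\mathbf 1)=0$, inequalities (\ref{eq:r2})--(\ref{eq:r4}) show that, for all $x$ and $z$,
\begin{equation}\label{eq:hom}
f(x\oplus z)\approx f(x)\oplus f(z),\qquad f(x\wedge z)\approx f(x)\wedge f(z),\qquad f(\mathbf 1)\approx\mathbf 1 .
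\end{equation}
They also give $y\approx f(x)$ for every compatible pair.

The rest of the argument is modelled on the long code test \cite{BGS}. Applying (R1) to each coordinate of $f$ gives an $\F_2$-linear map $L=(L_1,\dots,L_{s'})$ with $\bE_z|f(z)-L(z)|=O(\sqrt\delta s)$. For any fixed $x$,
\begin{align*}
|f(x)-L(x)|\leq{}&|f(x\oplus z)-(f(x)\oplus f(z))|\\
&+|f(z)-L(z)|+|f(x\oplus z)-L(x\oplus z)|.
\end{align*}
Averaging over $z$ shows that $f(x)\approx L(x)$ for every $x$. Hence (\ref{eq:hom}) also holds for $L$.

Suppose that $L_i$ involves at least two variables. Then the bilinear form $L_i(x\wedge z)\oplus L_i(x)L_i(z)$ is nonzero, as one sees by taking two different unit vectors in the support of $L_i$. It therefore equals $1$ for at least a quarter of all pairs $(x,z)$. By the second relation in (\ref{eq:hom}), there are $O(\sqrt\delta s)$ such indices $i$. By the third, there are $O(\sqrt\delta s)$ indices with $L_i=0$.

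Every other $L_i$ is a coordinate function $x\mapsto x_{\pi(i)}$. Defining $\pi$ arbitrarily on the exceptional indices, we have $y\approx(x_{\pi(i)})_i$ for every compatible pair. Since $s'\geq s/2$, the result follows for small enough $\delta$.
\end{proof}

\subsection{Counting matched point sets}

Set $\eta:=\delta/4$. Let $p$ be a prime, let $\Xi$ be a finite set of labels, and let $\varphi$ map $\Xi$ into a vector space over $\F_p$. A \emph{point} is a pair $(\xi,x)\in\Xi\times\{0,1\}^M$.

\begin{definition}\label{def:match}
A \textbf{separated matching} of size $s\geq1$ consists of points $(\xi_i,x_i)_{i\leq s}$ with nonzero weights $c_i\in\F_p$, and points $(\xi'_i,x'_i)_{i\leq s'}$ with weights $c'_i\in\F_p$, where $0\leq s'\leq(1+\eta)s$, such that
\begin{enumerate}
\item the vectors $\varphi(\xi_1),\dots,\varphi(\xi_s)$ are linearly independent;
\item $|x_i-x'_{i'}|\geq M/10$ for all $i$ and $i'$;
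\item for every polynomial $Q$ over $\F_p$ of degree at most two,
\[
\sum_{i\leq s}c_i\,Q(x_i)\,\varphi(\xi_i)=\sum_{i\leq s'}c'_i\,Q(x'_i)\,\varphi(\xi'_i).
\]
\end{enumerate}
We write $\mathcal E_s$ for the set of $s\times M$ Boolean matrices whose rows $x_1,\dots,x_s$ occur in this way.
\end{definition}

\begin{theorem}[Rigidity]\label{thm:rigid}
There is an absolute constant $C_0$ such that, if $M\geq C_0\log(p|\Xi|)$, then $|\mathcal E_s|\leq2^{(1-\eta)sM}$ for all $s\geq1$.
\end{theorem}
\begin{proof}
Fix $s'$, all the labels and all the weights. There are at most $(2s+1)(p|\Xi|)^{3s}$ choices. Take linear functionals $\theta_i$ with $\theta_i(c_l\varphi(\xi_l))=\mathbf 1_{i=l}$, and set $J_{ii'}:=\theta_i(c'_{i'}\varphi(\xi'_{i'}))$. This matrix does not depend on the bits.

Let $X$ and $X'$ be the matrices with rows $x_i$ and $x'_i$, and denote their columns by $X_\mu$ and $X'_\mu$. Applying the $\theta_i$ to condition 3 gives $X_\mu=JX'_\mu$ and $X_\mu\wedge X_\nu=J(X'_\mu\wedge X'_\nu)$. In particular, $X'$ determines $X$, and
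\begin{equation}\label{eq:kernel}
(\Delta_{X_\mu}J-J\Delta_{X'_\mu})X'_\nu=0\qquad\text{for all }\mu,\nu .
\end{equation}

Suppose that some pair $(X_\mu,X'_\mu)$ is not compatible. Once $\mu$ and $X'_\mu$ are chosen, (\ref{eq:kernel}) confines every column of $X'$ to a subspace of dimension at most $s'-\delta s\leq(1-\delta/2)s$. This case gives at most $M\,4^s\,2^{(1-\delta/2)sM}$ matrices $X$.

Suppose instead that all the pairs are compatible. If $|\mathcal X|\geq2^{(1-\delta)s}$,then summing the conclusion of Lemma \ref{lem:stab} over the columns gives $\sum_i|x'_i-x_{\pi(i)}|<s'M/10$. This contradicts condition 2. So this case gives at most $|\mathcal X|^M\leq2^{(1-\delta)sM}$ matrices.

Altogether, $|\mathcal E_s|\leq(2s+1)(p|\Xi|)^{3s}\cdot2M\,4^s\,2^{(1-\delta/2)sM}$. This is at most $2^{(1-\delta/4)sM}$ when $C_0$ is large enough.
\end{proof}

In both of our uses of this theorem, the labels will be
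\begin{equation}\label{eq:tensor}
\Xi=(\F_p^{2h})^j,\qquad\varphi(\xi^1,\dots,\xi^j)=\xi^1\otimes\cdots\otimes\xi^j .
\end{equation}
Condition 1 will come from the following estimate. See \cite{BHHKK} for related bounds.

\begin{lemma}\label{lem:tensor}
Let $U\subset(\F_p^{2h})^{\otimes j}$ be a subspace with $\dim U<h^j$. If $\xi\in\Xi$ is uniformly random, then $\varphi(\xi)\in U$ with probability at most $jp^{-h}$.
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$, the space $U$ is zero and the empty product is $1$. For $j\geq1$, let $U_v:=\{\tau:v\otimes\tau\in U\}$. The vectors $v$ with $\dim U_v\geq h^{j-1}$ span a space of dimension less than $h$, since $h$ independent ones would give a direct sum of dimension at least $h^j$ inside $U$. So $\xi^1$ is such a vector with probability at most $p^{-h}$. Otherwise, we apply the induction hypothesis to $U_{\xi^1}$.
\end{proof}

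\section{Typical paths and their reconstruction}\label{sec:paths}

\subsection{Coordinates along a path}

Assume that $n$ is large. By Bertrand's postulate, we may choose a prime $p$ such that $P:=p^{10}$ lies between $2^{-10}\lambda/\log\lambda$ and $\lambda/\log\lambda$. Set
\[
r:=\lceil\lambda^{1/4}\rceil,\quad h:=\lfloor2^r/\lambda^2\rfloor,\quad M:=\lfloor2^r/(4r)\rfloor,\quad B:=2^{7r+3}p^3,\quad \ell_0:=\lceil8\lambda\rceil,
\]
and let $j$ be the least integer with $h^j>n$. As $\log h\geq r-2\log\lambda-1$, we have
\begin{equation}\label{eq:rj}
rj=\lambda+O(\lambda^{3/4}\log\lambda),\qquad (2hj+1)\log p=o(M).
\end{equation}
In particular, Theorem \ref{thm:rigid} applies with the labels (\ref{eq:tensor}).

We work in $A_r$ over $\F_p$. Let $G$ be the finite group generated by $1+a$ and $1+b$. Recall that a Lyndon word is a word which is lexicographically smaller than each of its nontrivial rotations. There are $d\geq2^r/(2r)$ of these of length $r$. Let $\Lambda:A_r\to\F_p^d$ list their coefficients. The next two lemmas are proved in Appendix \ref{app:est}.

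\begin{lemma}[Equidistribution]\label{lem:mix}
For every $g\in G$ and a uniformly random word $x$ of length $B$, the vector $\Lambda(gS_r(x))$ takes each value with probability at most $2p^{-d}$.
\end{lemma}

\begin{lemma}[Anticoncentration]\label{lem:return}
For a uniformly random word $x$ of any length $\ell\geq\ell_0$, the element $S_r(x)$ takes each value with probability at most $n^{-3}$.
\end{lemma}

Since $2hj+M\leq d$, we can attach a point to each $g\in G$. Its label $\xi(g)\in\Xi$ consists of the first $2hj$ coordinates of $\Lambda(g)$. Its bits $x(g)\in\{0,1\}^M$ are obtained by applying the indicator function of $\{0,\dots,\frac{p-1}2\}$ to the next $M$ coordinates. As polynomials in the coefficients of $g$, the entries of $\varphi(\xi(g))$ have degree $j$ and those of $x(g)$ have degree at most $p-1$.

\subsection{Typical paths}

\begin{definition}
Let $u\in\{a,b\}^n$ and $g_t:=S_r(u_{\leq t})$. We call $u$ \textbf{typical} if
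\begin{enumerate}
\item[(T1)] $|x(g_t)-x(g_{t'})|\geq M/5$ whenever $|t-t'|\geq B$;
\item[(T2)] $\varphi(\xi(g_t))\notin\spn\{\varphi(\xi(g_{t'})):t'\leq t-B\}$ for every $t\geq B$;
\item[(T3)] for all $s\geq1$ and all times with $t_1\geq B$ and $t_{i+1}\geq t_i+B$, the matrix with rows $x(g_{t_1}),\dots,x(g_{t_s})$ is not in $\mathcal E_s$;
\item[(T4)] $g_t\neq g_{t'}$ whenever $|t-t'|\geq\ell_0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:typical}
A uniformly random word is typical with probability at least $1-2/n$.
\end{proposition}
\begin{proof}
Let $t\geq B$ and condition on $u_{\leq t-B}$. By Lemma \ref{lem:mix}, the law of $\xi(g_t)$ is at most twice the uniform law, and $x(g_t)$ takes each value with probability at most
\[
\epsilon:=2(1+1/p)^M2^{-M}=2^{-(1-o(1))M}.
\]
A Hamming ball of radius $M/5$ has at most $2^{3M/4}$ elements, so (T1) fails with probability at most $n^22^{3M/4}\epsilon$. By Lemma \ref{lem:tensor}, (T2) fails with probability at most $2njp^{-h}$. By successive conditioning and Theorem \ref{thm:rigid}, (T3) fails with probability at most
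\[
\sum_{s\geq1}n^s\,|\mathcal E_s|\,\epsilon^s\leq\sum_{s\geq1}\big(n\,2^{-\eta M/2}\big)^s .
\]
These three bounds are $o(1/n)$, because $M$ and $h$ exceed every fixed power of $\lambda$. Finally, Lemma \ref{lem:return} shows that (T4) fails with probability at most $n^2\cdot n^{-3}$.
\end{proof}

A typical path may still return to the same element of $G$ after fewer than $\ell_0$ steps. To handle these returns, we use a modular form of the polynomial method of \cite{KR,Sco}. Put $D:=\lceil2\ell_0/P\rceil$ and $K:=\lfloor c_0\sqrt D\rfloor+1$, with $c_0$ as in (R3). Then
\begin{equation}\label{eq:KP}
D=O(\log\lambda),\qquad KP=O\big(\lambda/\sqrt{\log\lambda}\big).
\end{equation}

\begin{lemma}\label{lem:poly}
Let $f\in\Z[y]$ be nonzero, with coefficients in $\{0,\pm1\}$ and degree at most $2\ell_0$. Then $(y-1)^{KP}$ does not divide $f$ modulo $p$.
\end{lemma}
\begin{proof}
Write $f(y)=\sum_{0\leq i<P}y^if_i(y^P)$. Each $f_i$ has coefficients in $\{0,\pm1\}$ and degree at most $D$. Modulo $p$, we have $(y-1)^{KP}=(y^P-1)^K$. If this divides $f$, then $(y-1)^K$ divides every $f_i$ modulo $p$.

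The first $K$ Taylor coefficients of $f_i$ at $1$ are integers of absolute value at most $(D+1)^{K+1}=\lambda^{o(1)}<p$. They must therefore be zero. Since some $f_i$ is nonzero, this contradicts (R3).
\end{proof}

\subsection{Main result}

\begin{theorem}[Reconstruction threshold]\label{thm:main}
There is an absolute constant $C$ such that the following holds for all large $n$, with $\lambda=\log_2n$.
\begin{enumerate}
\item If $k\leq\lambda-2\log\lambda-2$, then $D_k(n)\leq2^{n/2}$. In particular, at most $2^{n/2}$ words of length $n$ are determined by their $k$-decks.
\item If $\lambda+C\lambda/\sqrt{\log\lambda}\leq k\leq n$, then at least $(1-4/n)2^n$ words of length $n$ are determined by their $k$-decks.
\end{enumerate}
\end{theorem}
\begin{proof}
A deck consists of $2^k$ integers between $0$ and $n^k$. In the first case, this gives $\log D_k(n)\leq2^k(k\lambda+1)\leq n/2$.

For the second case, (\ref{eq:rj}) and (\ref{eq:KP}) allow us to choose $C$ so that
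\begin{equation}\label{eq:budget}
k\geq r\big(j+(r+2)(p-1)\big)+KP .
\end{equation}
We will show that distinct typical words have distinct $k$-decks. Each atypical word then shares its deck with at most one typical word, and the theorem follows from Proposition \ref{prop:typical}.

Suppose that $u\neq v$ are typical and have the same $k$-deck. Let $g_t:=S_r(u_{\leq t})$ and $g'_t:=S_r(v_{\leq t})$.

\smallskip
\emph{Step 1: Matching integrals give matching moments.}
For $z\in G$ and $0\leq e<KP$, define
\[
c_e(z):=\sum_{t:\,g_t=z,\ u_{t+1}=b}\binom te\;-\sum_{t:\,g'_t=z,\ v_{t+1}=b}\binom te\ \in\F_p .
\]
Let $\Pi$ be a polynomial in the coefficients of $z$, of degree at most $j+(r+2)(p-1)$. By Lemma \ref{lem:ibp} and (\ref{eq:budget}), the function $w\mapsto\binom{|w|}e\Pi(S_r(w))$ is the reduction modulo $p$ of some $F\in V_{k-1}$. Since $I_bF\in V_k$, we have $I_bF(u)=I_bF(v)$. That is,
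\begin{equation}\label{eq:moments}
\sum_{z\in G}c_e(z)\Pi(z)=0 .
\end{equation}
We claim that every $c_e$ vanishes. Suppose instead that some $c=c_e$ has nonempty support $\Sigma$.

\smallskip
\emph{Step 2: Thinning the support.}
Assign to each $z\in\Sigma$ an owner, $u$ or $v$, and a time at which the path of that owner visits $z$. Say that distinct $z,z'\in\Sigma$ \emph{conflict} if $|x(z)-x(z')|<M/10$, or if they have the same owner and their times differ by less than $B$.

The elements whose bits are at distance less than $M/10$ from a given $x(z)$ are at distance less than $M/5$ from one another. By (T1), each owner has at most $B$ of them. So each element conflicts with at most $4B$ others.

Choose $r$ independent uniformly random linear functionals $\theta_1,\dots,\theta_r$ on $A_r$, and partition $\Sigma$ into cells according to their values. Two distinct elements lie in the same cell with probability $p^{-r}$. Call an element \emph{spoiled} if it conflicts with another element of its cell. The expected proportion of spoiled elements is at most $4Bp^{-r}\leq\eta/100$. Hence, for some choice of functionals, there is a nonempty cell $\Sigma_0$ with at most $\eta N/100$ spoiled elements, where $N:=|\Sigma_0|$.

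On $\Sigma$, the indicator function of this cell has the form $\prod_{i\leq r}\big(1-(\theta_i(z)-\beta_i)^{p-1}\big)$. So (\ref{eq:moments}) gives
\begin{equation}\label{eq:cell}
\sum_{z\in\Sigma_0}c(z)\Pi(z)=0\qquad\text{whenever }\deg\Pi\leq j+2(p-1).
\end{equation}
A suitable product of $N-1$ affine functions vanishes at all but one element of $\Sigma_0$. Thus $N>j$, and in particular $N\geq100/\eta$.

\smallskip
\emph{Step 3: Applying rigidity.}
Exchanging $u$ and $v$ if necessary, we may assume that $u$ owns at least half of $\Sigma_0$. Let $Y$ consist of the unspoiled elements of $\Sigma_0$ which are owned by $u$ and have time at least $B$. The last condition excludes at most one element, so
\[
|Y|\geq\Big(\frac12-\frac\eta{50}\Big)N,\qquad|\Sigma_0\setminus Y|\leq(1+\eta)|Y| .
\]
Take the points $(\xi(z),x(z))$, with weights $c(z)$ for $z\in Y$ on one side, and with weights $-c(z)$ for $z\in\Sigma_0\setminus Y$ on the other. We check the conditions of Definition \ref{def:match}. The times in $Y$ are at least $B$ apart, so (T2) gives condition 1. Condition 2 holds because the elements of $Y$ are unspoiled. Condition 3 follows from (\ref{eq:cell}).

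We have found a separated matching, which contradicts (T3). So every $c_e$ vanishes.

\smallskip
\emph{Step 4: The first difference.}
Let $t_0$ be the length of the longest common prefix of $u$ and $v$, and put $z_0:=g_{t_0}=g'_{t_0}$. Consider
\[
f(y):=\sum_{t:\,g_t=z_0,\ u_{t+1}=b}y^t\;-\sum_{t:\,g'_t=z_0,\ v_{t+1}=b}y^t .
\]
Its coefficients lie in $\{0,\pm1\}$, and the coefficient of $y^{t_0}$ is nonzero. By (T4), only exponents with $|t-t_0|<\ell_0$ occur. Modulo $p$, its $e$-th Taylor coefficient at $1$ is $c_e(z_0)$, so $(y-1)^{KP}$ divides $f$ modulo $p$. After dividing $f$ by a power of $y$, this contradicts Lemma \ref{lem:poly}.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Reconstruction in polynomial time}
Theorem \ref{thm:main} does not supply an efficient algorithm. With a larger constant, Prony's method does.

\begin{proposition}\label{prop:alg}
Let $q=\lceil3\lambda\rceil$. For large $n$, all but a fraction $1/n$ of the words of length $n$ can be recovered from their $(2q+2)$-decks in time $n^{O(1)}$.
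\end{proposition}
\begin{proof}
Work over $\mathbb Q$ and regard $s_t:=S_q(u_{\leq t})$, for $0\leq t<n$, as column vectors. The first $q$ of them are independent. By Lemma \ref{lem:fresh}, each later one lies in the span of its predecessors with probability at most $n2^{-q}$. So all are independent with probability at least $1-1/n$. In that case, the matrix
\[
H_i:=\sum_{t:\,u_{t+1}=b}(t-i)\,s_ts_t^{\mathsf T}
\]
has rank $\binom ub-\mathbf 1_{u_{i+1}=b}$, which reveals $u_{i+1}$. It has $O(n^3)$ rows. The recursion in Lemma \ref{lem:ibp} expresses each entry in terms of $2^{O(q)}$ counts of length at most $2q+2$.
\end{proof}

\subsection{Deletion channels that keep very few letters}
A \emph{trace} of $u$ keeps each letter independently with probability $\sigma$. For constant $\sigma$, a random word can be recovered from $n^{o(1)}$ traces \cite{HPP}. The next bound remains quasipolynomial even when $\sigma=1/n$, so that a trace has one letter on average.

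\begin{corollary}
For every $\sigma\in(0,1]$, a uniformly random word can be recovered with probability $1-O(1/n)$ from $(n/\sigma)^{(2+o(1))\log n}$ independent traces.
\end{corollary}
\begin{proof}
Take $k=(1+o(1))\lambda$ as in Theorem \ref{thm:main}. If $|w|=k$, then the number of occurrences of $w$ in a trace lies in $[0,n^k]$ and has mean $\sigma^k\binom uw$. By Hoeffding's inequality, $O(\lambda(n/\sigma)^{2k})$ traces estimate all $2^k$ means with error less than $\sigma^k/2$, with probability at least $1-1/n$. Rounding gives the deck.
\end{proof}

\subsection{Reed--Muller codes of high rate}
Consider the binary code of length $2^m$ whose parity checks are the polynomials on $\F_2^m$ of degree at most $\kappa$. Abbe, Shpilka and Wigderson \cite{ASW} showed that it corrects about $\binom m{\lfloor(\kappa-1)/2\rfloor}$ random errors when $\kappa=o(\sqrt{m/\log m})$. For fixed $\kappa$, counting syndromes limits the number to $O(m^{\kappa-1})$. The capacity theorem of \cite{AS} concerns constant rates, and we know of no improvement to the exponent of \cite{ASW} in this regime.

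\begin{theorem}\label{thm:rm}
There is an absolute constant $c>0$ with the following property. Let $3\leq\kappa\leq c\sqrt{m/\log m}$, and let $E$ be the set formed by $N\leq(cm/\kappa)^{\kappa-2}$ independent uniform points of $\F_2^m$. With probability $1-o(1)$ as $m\to\infty$, no set $E'\neq E$ with $|E'|\leq|E|$ satisfies
\[
\sum_{z\in E}\Pi(z)=\sum_{z\in E'}\Pi(z)\qquad\text{for all $\Pi$ of degree at most }\kappa .
\]
Thus minimum distance decoding corrects the error pattern $E$.
\end{theorem}
\begin{proof}
Use (\ref{eq:tensor}) with $p=2$, $j=\kappa-2$ and $h=\lfloor c'm/j\rfloor$. The first $2hj$ coordinates of a point form its label, and the other $M=m-2hj$ form its bits. Fix $c'$ small enough that $M\geq m/2$ and Theorem \ref{thm:rigid} applies. If $c$ is small in terms of $c'$, then $N<h^j$ and $\log N\leq h/2$. Also, $\log N=o(m)$.

Call a set $E'$ as above a \emph{rival} of $E$. Then $E\setminus E'$ is nonempty and at least as large as $E'\setminus E$. Call the rival \emph{separated} if the bits of every point of $E\setminus E'$ are at distance at least $M/10$ from those of every point of $E'\setminus E$. If the tensors of the $N$ labels are independent, then a separated rival gives a separated matching. By Lemma \ref{lem:tensor} and Theorem \ref{thm:rigid}, a separated rival therefore exists with probability at most
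\[
Nj2^{-h}+\sum_{s\geq1}\big(N2^{-\eta M}\big)^s=o(1).
\]

Now let $E'$ be any rival of $E$, and let $T\in GL_m(\F_2)$ be uniformly random. Then $TE'$ is a rival of $TE$. Each of the at most $N^2$ relevant differences is sent to a uniformly random nonzero vector, whose bits have weight less than $M/10$ with probability at most $2^{-M/2}$. So $TE'$ is separated with probability at least $\frac12$. Since $TE$ has the same law as $E$, the probability that $E$ has a rival is at most twice the bound above.
\end{proof}

\section{Conclusion and future work}

By treating words as piecewise linear paths and asking when their iterated integrals can match, we have shown that almost every word is determined by its deck at asymptotically the first level that counting allows. Several questions remain.

\begin{itemize}
\item \textbf{The width of the threshold}

The two bounds in Theorem \ref{thm:main} differ by $O(\lambda/\sqrt{\log\lambda})$, mostly because of Lemma \ref{lem:poly}. We do not know whether the threshold is $\lambda-\Theta(\log\lambda)$.

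\item \textbf{Efficient reconstruction near the threshold}

Can a typical word be recovered in polynomial time when $k\leq(2-\varepsilon)\lambda$, where moment matrices have too small a rank?

\item \textbf{Reed--Muller codes at capacity}

For fixed $\kappa$, Theorem \ref{thm:rm} is a factor of order $m$ below the counting bound. The loss comes from our use of moments of degree two, rather than one, in the bits.
\end{itemize}

\appendix

\section{Estimates for random paths}\label{app:est}

We use the notation of Section \ref{sec:paths}, and write $\alpha:=1+a$ and $\beta:=1+b$.

\begin{proof}[Proof of Lemma \ref{lem:mix}]
Each Lyndon word $w$ of length $r$ has an iterated Lie bracketing $[w]$ which equals $w$ plus an integer combination of lexicographically larger words of length $r$ \cite[Theorem 5.1]{Reu}. So the vectors $\Lambda([w])$ form a basis of $\F_p^d$.

Replacing the letters by $\alpha,\beta$ and the brackets by group commutators gives the element $z_w=1+[w]$ of $G$. It is central, and $\Lambda(gz_w)=\Lambda(g)+\Lambda([w])$ for $g\in G$. By induction on the bracketing, $z_w$ is a product of at most $L:=4^r$ factors $\alpha^{\pm1},\beta^{\pm1}$, whose exponents sum to zero.

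Let $\psi$ be a nontrivial character of $\F_p^d$. Choose $w$ with $\zeta:=\psi(\Lambda([w]))\neq1$, so that $|\zeta-1|\geq4/p$. Give $G$ the uniform probability measure, and let
\[
\mathcal H:=\{f\in L^2(G):f(gz_w)=\zeta f(g)\text{ for all }g\}.
\]
This space contains $\psi\circ\Lambda$. As $z_w$ is central, it is preserved by the unitary operators $R_yf(g):=f(gy)$. Put $T:=\frac12(R_\alpha+R_\beta)$ and $\epsilon:=(pL)^{-2}$. We claim that $\|T^{2L}\|^2\leq1-\epsilon$ on $\mathcal H$.

Otherwise, there is a unit vector $f\in\mathcal H$ such that $f_i:=T^if$ satisfies $\|f_i\|^2>1-\epsilon$ for $0\leq i\leq2L$. For $y\in\{\alpha,\beta\}$ and $i<2L$, the parallelogram law gives
\[
\|f_i-R_y^{-1}f_{i+1}\|^2=\|R_yf_i-f_{i+1}\|^2=\|f_i\|^2-\|f_{i+1}\|^2<\epsilon .
\]
Apply the factors of $z_w$ to $f_L$ one at a time. Each factor changes the index by one, with an error of at most $\sqrt\epsilon$. The index stays in $[0,2L]$ and ends at $L$. Hence $|\zeta-1|\,\|f_L\|\leq L\sqrt\epsilon=1/p$, which is impossible. This proves the claim.

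Since $B=2L\cdot\epsilon^{-1}\cdot2^{r+2}p$, it follows that $\|T^B\|\leq\exp(-2^{r+1}p)\leq p^{-2^{r+1}}$ on $\mathcal H$. We also have $|G|\leq p^{2^{r+1}}$ and $d\leq2^r$. Therefore
\[
\big|\bE\,\psi\big(\Lambda(gS_r(x))\big)\big|=\big|T^B(\psi\circ\Lambda)(g)\big|\leq|G|^{1/2}p^{-2^{r+1}}\leq p^{-d}.
\]
The result now follows by Fourier inversion on $\F_p^d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:return}]
By conditioning on all but the last $\ell_0$ letters, we may assume that $\ell=\ell_0$. It suffices to fix a word $y$ of length $\ell$ and bound the probability that $S_r(x)=S_r(y)$.

Let $q:=\lfloor(r-1)/2\rfloor$, and let $U\subset A_q$ be the span over $\F_p$ of $S_q(y_{\leq t})$ for $0\leq t<\ell$. Call a time $t<\ell$ \emph{redundant} if
\[
S_q(x_{\leq t})\in U+\spn\{S_q(x_{\leq t'}):t'<t\}.
\]

Suppose that $S_r(x)=S_r(y)$. For $F,F'\in V_q$, Lemma \ref{lem:ibp} gives $(I_a+I_b)(FF')\in V_r$, and so
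\[
\sum_{t<\ell}F(x_{\leq t})F'(x_{\leq t})\equiv\sum_{t<\ell}F(y_{\leq t})F'(y_{\leq t})\pmod p .
\]
Modulo $p$, the elements of $V_q$ are the linear functionals of $S_q$. As $F$ ranges over those which vanish on $U$, the vectors $(F(x_{\leq t}))_{t<\ell}$ thus form a self-orthogonal subspace of $\F_p^\ell$. Its dimension is at most $\ell/2$, and it equals the number of times which are not redundant. So at least $\ell/2$ times are redundant. In particular, some residue class modulo $q$ contains at least $\ell/(2q)-1$ redundant times $t\geq q$.

Whether $t$ is redundant depends only on $x_{\leq t}$. By Lemma \ref{lem:fresh}, the conditional probability of this event given $x_{\leq t-q}$ is at most $2\ell\,2^{-q}$. A union bound over the residue classes and their subsets shows that $S_r(x)=S_r(y)$ has probability at most
\[
q\,2^{\ell/q+1}\big(2\ell\,2^{-q}\big)^{\ell/(2q)-1}=2^{-(1/2-o(1))\ell}\leq n^{-3},
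\]
where we used $\log\ell=o(q)$, $q=o(\ell)$ and $\ell\geq8\lambda$.
\end{proof}

\end{document}
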